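\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\et}{\text{\'et}}
\newcommand{\dR}{\mathrm{dR}}
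\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}

\begin{document}

\title{Uniform and optimal restrictions on geometric monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Litt showed that a representation of the fundamental group of a normal
complex variety $X$ which arises from geometry, and is trivial modulo a high
power $p^N$, is unipotent. His $N$ depends on the Galois image attached to
$X$. For motivic representations of any rank and weight on a curve, we bound
the level in terms of only the genus, the number of punctures and the degree
of a number field of definition. For arbitrary subquotients we obtain the
same bound up to a factor given by the Faltings height. At each prime we give
an explicit $N$ in terms of a different, and show that it is optimal. We also
show that every level occurs in genus zero, so no bound in terms of the
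gonality exists.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a normal complex variety. Following Litt \cite{L16}, we say that a
representation
$$\rho:\pi_1(X)\to GL_n(\Z)$$
\emph{arises from geometry} if it is the monodromy of a locally constant
subquotient of $R^i\pi_*\Z$, for some morphism of varieties $\pi:Y\to X$.
The main theorem of \cite{L16} gives, for each prime $p$, an integer $N(X,p)$
such that every such $\rho$ which is trivial mod $p^{N(X,p)}$ is unipotent.
This integer is independent of the rank and the weight of $\rho$. It does
depend on the size of a Galois image, whose variation with $X$ is not
understood. Our aim is to find what $N$ really depends on, and how large it
must be.

\subsection{Main results: applications}

Our strongest statements concern \emph{motivic} representations, those cut
out of the cohomology of a family by algebraic correspondences
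(Definition \ref{motivic}). They include the monodromy of any Abelian scheme
and, more generally, of any $R^i\pi_*\Z$ which is locally constant (taken
modulo torsion). The Hodge conjecture implies that everything arising from
geometry is motivic.

\begin{theorem}\label{uniform}
For all $g,s,d$ there is a constant $C=C(g,s,d)$ with the following property.
Let $X$ be a smooth curve of genus $g$ with $s$ punctures, defined over a
number field of degree $d$. Suppose that $\rho:\pi_1(X)\to GL_n(\Z)$ arises
from geometry, is trivial modulo an integer $M\geq1$, and is not unipotent.
\begin{enumerate}
\item If $\rho$ is motivic, or if $g\leq 1$, then $M\leq C$.
\item In general $M\leq Ce^{2h}$, where $h$ is the stable Faltings height of
the Jacobian of the compactification of $X$.
\end{enumerate}
\end{theorem}

At a single prime the bound is explicit. Normalize the $p$-adic valuation by
$v(p)=1$. For a finite extension $K/\Q_p$ with different $\mathfrak{D}_K$ and
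ramification index $e_K$, put
$$\beta_K=v(\mathfrak{D}_K)+\frac1{e_K}+\frac2{p-1},\qquad
\beta_K^{\mathrm{cr}}=v(\mathfrak{D}_K)+\frac2{p-1}.$$
Let $X=\overline X\setminus S$ be a smooth complex curve. We say that $X$ has
\emph{semistable reduction over $K$} if, for some isomorphism
$\C\simeq\overline K$, it descends to $K$ in such a way that $\overline X$ has
a semistable model $\XX/\OO_K$ and the points of $S$ are $K$-rational. The
reduction is \emph{good} if $\XX$ is smooth and the points of $S$ have
distinct reductions.

\begin{theorem}\label{explicit}
Let $X$ be a smooth complex curve with semistable reduction over $K$. Let
$\rho:\pi_1(X)\to GL_n(\Z)$ arise from geometry, and suppose that $\rho$ is
motivic or that $X$ has genus at most one. If $\rho$ is trivial mod $p^N$ for
some $N>\beta_K$, then $\rho$ is unipotent. If the reduction is good,
$N>\beta_K^{\mathrm{cr}}$ suffices.
\end{theorem}

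We prove this for rational exponents $N$ as well, in the sense of
Definition \ref{level}. The bound involves nothing about $X$ beyond $K$. For
example, $N=1$ works for every curve with good reduction over an unramified
extension of $\Q_p$, if $p\geq5$.

\begin{corollary}\label{degree}
Let $k\subset\C$ be a finitely generated field, of degree $d$ over a purely
transcendental extension of $\Q$. Let $X/k$ be a smooth curve of genus $g$
with $s$ punctures. Then the conclusion of Theorem \ref{explicit} holds
whenever
$$N>1+v(d)+v(s!)+\sum_{j\geq0}\left\lfloor\frac{2g}{p^j(p-1)}\right\rfloor
+\frac2{p-1}.$$
The term $v(s!)$ may be omitted if the punctures are $k$-rational.
\end{corollary}

These bounds pass to normal varieties of any dimension by taking curve
sections; see Remark \ref{higher}.

One would most like a bound in terms of the genus or the gonality alone. Litt
singles out this uniformity as the one his theorem lacks
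\cite[\S1.4]{L16}. It is false.

\begin{theorem}\label{examples}
For every $M\geq2$, the curve
$$X_M=\PP^1\setminus(\{0,\infty\}\cup\mu_M)$$
carries an absolutely irreducible representation $\pi_1(X_M)\to GL_n(\Z)$,
with $n\geq2$, which arises from geometry, is motivic, and is trivial mod $M$.
If $M=p^a$ and $r<a+\frac1{p-1}$, it can be chosen to have level at least $r$
in the sense of Definition \ref{level}.
\end{theorem}

The same examples show that our explicit bounds are sharp. The curve $X_{p^a}$
has semistable reduction over $K=\Q_p(\mu_{p^a})$, and
$$\beta_K=a+\frac1{p-1}+\frac1{p^{a-1}(p-1)}.$$
For $p$ odd and $p^a>3$, Theorem \ref{explicit} therefore gives $N=a+1$, while
$N=a$ fails. Letting $a\to\infty$ shows, for every $p$, that neither the
coefficient of the different nor the constant $\frac2{p-1}$ in $\beta_K$ can be
lowered. Since $X_M$ is defined over $\Q$, the dependence on $s$ in
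Theorem \ref{uniform} is also necessary.

We fall short in two respects. For $g\geq2$ and subquotients not known to be
motivic, we cannot remove the height without the Hodge conjecture. And we do
not know whether the dependence on $d$ is needed once $g$ and $s$ are fixed.

\subsection{Main results: theory and outline of the proofs}

As in \cite{L16}, we split the group ring of $\pi_1$ into eigenspaces and show
that the denominators grow linearly. Litt splits it by weights, using
homotheties in a global Galois group. We use the Hodge--Tate decomposition,
whose denominators can be bounded locally.

\emph{Step 1 (Section \ref{periods}).} We prove an integral form of Tate's
theorem that $\Cp(i)$ has no invariants for $i\neq0$.

\begin{theorem}\label{key}
Let $K/\Q_p$ be finite. There is a constant $c_K$ with the following property.
Let $T$ be a stable lattice in a semistable representation of $G_K$ with
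Hodge--Tate weights in $[1,n]$. Then every $G_K$-equivariant $\Z_p$-linear map
$T\to\Cp/\OO_{\Cp}$ is killed by all scalars of valuation at least
$$\beta_K\,n+\log_pn+c_K.$$
If the representation is crystalline, $\beta_K$ may be replaced by
$\beta_K^{\mathrm{cr}}$.
\end{theorem}

\emph{Step 2 (Section \ref{at-p}).} The algebra generated by a monodromy
group which is very close to the identity is well approximated by semistable
representations with non-negative weights. Step 1 forces its own weights to be
non-negative. It is self-dual, so they vanish. It follows that the
representation is pulled back from the special fiber of $\XX$
(Theorem \ref{local}).

\emph{Step 3 (Section \ref{at-2}).} At a prime of bad reduction we have
$\beta_K>1$, so Step 2 needs triviality mod $p^2$. For large $p$ we close this
gap using Frobenius elements above $2$ and class field theory.

\emph{Step 4 (Section \ref{applications}).} For a motivic representation, the
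vanishing of Hodge--Tate weights transfers to complex Hodge theory and gives
finite monodromy. For a general one, Step 2 produces an isogeny which lowers
the Faltings height of the Jacobian.

\subsection{Relation to earlier results}

The closest work is \cite{L16}, published in revised form as \cite{L18}, and
its sequels. Litt \cite{L21} showed that for fixed $X$ the exponent tends to
zero as $p\to\infty$. Kadets and Litt \cite{KL} extended the original theorem
to positive characteristic. In these papers the constant depends on the
homotheties in the Galois image on $H^1$, or on a Frobenius element at a place
of good reduction. To our knowledge neither is controlled by $(g,s,d)$ when
$g\geq2$; a uniform bound for homotheties would imply uniform boundedness of
torsion on Jacobians over number fields. In genus zero, Litt's bound
\cite[\S7.2]{L16} is already explicit, and can be smaller than ours. For
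$X_{p^a}$ with $p$ odd it equals $a+\frac1{p-1}$, and Theorem \ref{examples}
shows that this is the exact threshold.

Nadel \cite{Nadel} and Hwang--To \cite{HT} bound level structures on Abelian
varieties over complex function fields. Looper--Yap \cite{LY} have recently
proved the geometric torsion conjecture; see also Gao--Gu \cite{GG}. Those
bounds are uniform in the genus or gonality, but they concern weight one and
depend on the dimension. In Theorem \ref{examples} the rank and weight are not
bounded.

Litt remarks at the end of \cite[\S5.2]{L16} that integral $p$-adic Hodge
theory can replace his estimates, though he obtained no improvement from it.
Our Step 1 rests on the integral Sen operator of Gao--Liu \cite{GL}, which
builds on work of Bhatt--Lurie and Gao--Min--Wang. Limits of torsion
semistable representations with slowly growing weights were studied by Gao
\cite{Gao}. Step 2 uses Petrov's theorem \cite{Petrov}. Step 3 adapts the
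linearization method of \cite{KL}, with Bryuno's way of summing small
divisors, and Mazur's analysis of isogeny characters. The use of heights in
Step 4 follows Faltings \cite{Fa}.

\subsection{Notation}

Curves are smooth and geometrically connected. For a variety over a subfield
of $\C$, $\pi_1$ is the fundamental group of the complex points and
$\pi_1^{\et}$ is its profinite completion. We write $G_k$ for an absolute
Galois group, $\chi$ for the cyclotomic character, and $\XX_0$ for the
geometric special fiber of $\XX$. The representation $\Q_p(1)$ has Hodge--Tate
weight $1$. For $r\in\Q$, $p^r$ is any element of valuation $r$.

\section{Preliminaries on fundamental groups}

\subsection{Arithmetic representations and their levels}

A continuous irreducible $\Qpb$-representation $V$ of $\pi_1^{\et}(X)$ is
\emph{arithmetic} if its isomorphism class is fixed by $G_k$, for some finitely
generated $k\subset\C$ over which $X$ is defined. Equivalently, $V$ extends to
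a local system on $X_k$ for some such $k$ \cite[\S3.1]{L21}. Spreading out
shows that the irreducible constituents of a representation arising from
geometry are arithmetic. Suppose that $X$ descends to a $p$-adic field $K$ via
$\C\simeq\overline K$. Every finitely generated subfield of $\C$ lies in a
finite extension of $K$, so $V$ extends to $X_{K'}$ for some finite $K'/K$.

\begin{defn}\label{level}
A representation has \emph{level at least $r$} (at $p$) if each of its
irreducible constituents over $\Qpb$ preserves a $\overline{\Z}_p$-lattice on
which it is trivial mod $p^r$. It has level \emph{greater than} $\beta$ if this
holds for some rational $r>\beta$.
\end{defn}

A representation which is trivial mod $p^N$ has level at least $N$: take the
lattices induced on the graded pieces of a composition series.

\begin{lemma}\label{torsion-free}
Let $V$ be an irreducible arithmetic representation on a curve, of level
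greater than $\frac1{p-1}$, with image $\Gamma$. Then $\Gamma$ is a
torsion-free pro-$p$ group which injects into $PGL(V)$. If $\Gamma$ is finite
or Abelian, then $V$ is trivial.
\end{lemma}

\begin{proof}
A root of unity $\zeta\neq1$ has $v(\zeta-1)\leq\frac1{p-1}$, so the pro-$p$
group $\Gamma$ is torsion-free. The character $\det V$ factors through the
$G_k$-coinvariants of $H_1(X,\Z_p)$, which are finite by weights. So $\det V$
has finite order, and is trivial for the same reason. Scalars in $\Gamma$ thus
have finite order, and are trivial. If $\Gamma$ is Abelian then $V=\det V$.
\end{proof}

\subsection{Motivic representations}

\begin{defn}\label{motivic}
A representation $\rho:\pi_1(X)\to GL_n(\Z)$ is \emph{motivic} if there are a
smooth dense open $U\subset X$ and a complex $H'\to H\to H''$ of local systems
on $U$ such that:
\begin{enumerate}
\item each term is a finite direct sum of local systems $R^i\pi_*\Q(j)$, with
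$\pi$ smooth and projective over $U$;
\item the maps are induced by algebraic correspondences over $U$ with rational
coefficients;
\item $\rho_\Q|_U$ and the middle cohomology of the complex have the same
non-trivial irreducible constituents, ignoring multiplicities.
\end{enumerate}
\end{defn}

The property is preserved by pullback along maps whose image meets $U$.

\begin{example}\label{motivic-examples}
Let $\pi:Y\to X$ be any morphism. Over a dense open set, the weight spectral
sequence \cite{De} presents the graded pieces of $R^i\pi_*\Q$ and $R^i\pi_!\Q$
as the cohomology of such complexes, whose differentials are sums of pullbacks
and Gysin maps. So these sheaves are motivic when they are locally constant.
If $\pi$ is smooth and a finite group $G$ acts on $Y/X$, equivariant resolution
gives the same for the image of an idempotent of $\Q[G]$.

The projector onto an isotypic part of $R^i\pi_*\Q$, with $\pi:Y\to U$ smooth
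projective, is a flat Hodge class. It comes from a Hodge class on a smooth
compactification of $Y\times_UY$. Hence the Hodge conjecture implies that every
representation arising from geometry is motivic.
\end{example}

\subsection{The group ring and the monodromy algebra}\label{algebra}

Let $X$ be an affine curve over a number field or $p$-adic field $k$, with a
rational basepoint $x$. The maximal pro-$p$ quotient $\Pi$ of its geometric
fundamental group is free. Let $\Lambda=\Z_p[[\Pi]]$, with augmentation ideal
$\II$. This is a ring of non-commutative power series, on which $G_k$ acts with
$\II^j/\II^{j+1}=H_1(X,\Z_p)^{\otimes j}$.

\begin{lemma}\label{semistable}
Suppose that $k=K$ is $p$-adic and that $X$ has semistable reduction over $K$.
Then $(\Lambda/\II^n)[1/p]$ is semistable with Hodge--Tate weights in
$[0,n-1]$. It is crystalline if the reduction is good and $x$ does not meet a
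puncture in the special fiber.
\end{lemma}

\begin{proof}
The representation is potentially semistable \cite{DN}. It is an iterated
extension of tensor products of $\Q_p(1)$ and the rational Tate module of the
Jacobian. These two are semistable with weights in $[0,1]$. So inertia acts on
$D_{\mathrm{pst}}$ both unipotently and through a finite group, hence
trivially. The last assertion is Olsson's comparison theorem \cite{Ol}.
\end{proof}

Let $V$ be a finite direct sum of irreducible arithmetic representations, of
level at least $r>0$. It factors through $\Pi$ and has finitely many
$G_k$-conjugates $V^\sigma$. Its \emph{monodromy algebra} $A$ is the image of
$$\Lambda\to\prod_\sigma\End(V^\sigma).$$
The kernel is $G_k$-stable, so $G_k$ acts continuously on $A$. The ring $A$ is
finite free over $\Z_p$, and $A[1/p]$ is semisimple. Each $V^\sigma$ has level
at least $r$. Thus the quotient map $\alpha:\Lambda\to A$ satisfies
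\begin{equation}\label{decay}
\alpha(\II^n)\subset p^{\lfloor rn\rfloor-c}A
\end{equation}
for a constant $c$ independent of $n$.

\section{Integral Hodge--Tate periods}\label{periods}

We fix a finite extension $K/\Q_p$ and prove Theorem \ref{key}.

\subsection{The rank one estimate}

\begin{lemma}\label{tate}
There is a constant $c_K$ such that, for all integers $i\neq0$ and all
$w\in\Cp$,
$$v(w)\geq\inf_{g\in G_K}v\big(\chi(g)^ig(w)-w\big)-v(i)-c_K.$$
\end{lemma}

\begin{proof}
Let $m$ be the infimum, and let $L$ be the completion of $K(\mu_{p^\infty})$.
By the Ax--Sen--Tate estimate there is $w'\in L$ with $v(w-w')\geq m-c_1$. So we
may assume that $w\in L$. Tate's normalized traces
\cite[Proposition 4.1.1]{BC} give $\gamma\in G_K$, a constant $c_2$, and a
$\gamma$-stable topological decomposition $L=L_0\oplus L_1$ such that $\gamma$
fixes $L_0$ and
$$v(\gamma y-y)\leq v(y)+c_2\quad(y\in L_1),\qquad
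\max(c_2,1)<v(\chi(\gamma)-1)<\infty.$$
On $L_0$ the operator $\chi(\gamma)^i\gamma-1$ raises valuations by exactly
$v(i)+v(\chi(\gamma)-1)$. On $L_1$ we write it as
$(\gamma-1)+(\chi(\gamma)^i-1)\gamma$, and see that it raises valuations by at
most $c_2$. The two projections are bounded, so the lemma follows.
\end{proof}

\subsection{Breuil--Kisin modules}

Let $\varpi$ be a uniformizer of $K$, with Eisenstein polynomial $E(u)$ over the
Witt ring $W$ of the residue field. Embed $\mathfrak S=W[[u]]$ in
$A_{\mathrm{inf}}\subset B^+_{\dR}$ by $u\mapsto[\varpi^\flat]$. Both $E$ and
Fontaine's element $t$ generate the kernel of $\theta:B_{\dR}^+\to\Cp$. Let
$\mu_1=[\epsilon^{1/p}]-1$, so that $\theta(\mu_1)=\zeta_p-1$.

Let $T$ be as in Theorem \ref{key}, and put $U=T^\vee$ and
$D=D_{\dR}(U[1/p])$. The filtration of $D$ has its jumps in $[1,n]$. Put
$a=\varpi E'(\varpi)$, or $a=E'(\varpi)$ in the crystalline case. The slope
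asserted in Theorem \ref{key} is then
$$\beta=v(a)+\frac2{p-1}.$$
The Breuil--Kisin module of $T$ is a free $\mathfrak S$-submodule
$\gM\subset A_{\mathrm{inf}}\otimes U$ of the same rank as $U$. We use three
known facts about it.
\begin{enumerate}
\item[(K1)] $\mu_1^n(A_{\mathrm{inf}}\otimes U)\subset A_{\mathrm{inf}}\gM$
\cite[Theorem 3.2.2]{Liu}.
\item[(K2)] Inside $B_{\dR}\otimes U=B_{\dR}\otimes_KD$, we have
$\gM\subset K((E))\otimes_KD$. This is part of Kisin's construction
\cite[\S1.2 and Proposition 2.1.5]{Kisin}.
\item[(K3)] Let $\Theta$ be the operator on $(\gM/E\gM)[1/p]$ induced by
$-E\frac{d}{dE}\otimes1$. It is the reduction of Kisin's $N_\nabla$, scaled to
have the Hodge--Tate weights as eigenvalues. Then $a\Theta$ preserves
$\gM/E\gM$ \cite[Theorems 1.2 and 1.5]{GL}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{key}]
Let $\mathcal L_0=\theta(\gM)$, and let $\mathcal L$ be its $\OO_{\Cp}$-span. By
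(K1),
\begin{equation}\label{sandwich}
p^{n/(p-1)}(\OO_{\Cp}\otimes U)\subset\mathcal L\subset\OO_{\Cp}\otimes U.
\end{equation}
In particular $\mathcal L_0\simeq\gM/E\gM$, and an $\OO_K$-basis of
$\mathcal L_0$ is a basis of $\Cp\otimes U$.

By (K2), $\gM$ lies in
$\Fil^0(K((E))\otimes D)=\sum_iE^{-i}K[[E]]\otimes\Fil^iD$. Counting dimensions
gives
$$\mathcal L_0[1/p]=\bigoplus_{i=1}^nD_i,\qquad
D_i=\theta(E^{-i}\Fil^iD)\simeq\operatorname{gr}^iD.$$
On $D_i$ the operator $\Theta$ acts by $i$. An element $g\in G_K$ multiplies the
vectors of $D_i$ by $z_g^{-i}$, where $z_g=\theta(g(E)/E)$. The projector onto
$D_i$ is
$$P_i=\prod_{1\leq j\leq n,\ j\neq i}\frac{a\Theta-aj}{a(i-j)}.$$
We have $v\big((i-1)!\,(n-i)!\big)\leq n/(p-1)$. So by (K3), the matrix of $P_i$
in a basis of $\mathcal L_0$ has entries in $K$ of valuation at least
$-n\big(v(a)+\frac1{p-1}\big)$.

An equivariant map $T\to\Cp/\OO_{\Cp}$ lifts to an element $y\in\Cp\otimes U$
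with $gy-y\in\OO_{\Cp}\otimes U$ for all $g$. Let $\lambda$ be a coordinate
functional for a basis of $\mathcal L_0$, and put $w=\lambda(P_iy)$. The
functional $\lambda P_i$ is $K$-valued on $D_i$ and kills the other $D_j$. Hence
$\lambda(P_igy)=z_g^{-i}g(w)$. By \eqref{sandwich} and the bound on $P_i$,
$$v\big(z_g^{-i}g(w)-w\big)\geq-\beta n\qquad(g\in G_K).$$
Let $\tau=\theta(t/E)\in\Cp^\times$. Then $g(\tau)=\chi(g)z_g^{-1}\tau$, so
$$\chi(g)^{-i}g(\tau^iw)-\tau^iw=\tau^i\big(z_g^{-i}g(w)-w\big).$$
Apply Lemma \ref{tate} to $\tau^iw$. The valuation of $\tau^i$ cancels, and we
get $v(w)\geq-\beta n-\log_pn-c_K$. Summing over $i$ gives the same bound for
$\lambda(y)$. As $\mathcal L\subset\OO_{\Cp}\otimes U$, the theorem follows.
\end{proof}

\begin{remark}
The crystalline slope is exactly attained for $K=\Q_p(\mu_{p^b})$ with $p$ odd.
Let $\gamma$ generate the Galois group of $K(\mu_{p^\infty})/K$. The lattice
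$\Z_p[\gamma]/\prod_{i=1}^n(\gamma-\chi(\gamma)^i)$ has a trivial cyclic
quotient of order $p^{bn+v(n!)}$, and $\beta_K^{\mathrm{cr}}=b+\frac1{p-1}$.
\end{remark}

\section{Galois action at places above $p$}\label{at-p}

\subsection{Descent to the special fiber}

The next result holds for all arithmetic representations.

\begin{theorem}\label{local}
Let $X$ be a curve with semistable reduction over $K$, with model $\XX$. Let $V$
be an irreducible arithmetic representation of level greater than $\beta_K$, or
greater than $\beta^{\mathrm{cr}}_K$ if the reduction is good. Extend $V$ to
$X_{K'}$ with $K'/K$ finite.
\begin{enumerate}
\item At every closed point of $X_{K'}$, the stalk of $\End(V)$ is de Rham with
all Hodge--Tate weights zero.
\item $V$ factors through the specialization map
$\pi_1^{\et}(X)\to\pi_1^{\et}(\XX_0)$.
\item If $X$ has genus at most one, then $V$ is trivial.
\end{enumerate}
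\end{theorem}

\begin{proof}
Write $\beta$ for the relevant constant, and let $V$ have level at least
$r>\beta$. Unramified extensions of $K$ do not change $\beta$. After making one,
we may remove a rational point to make $X$ affine, and choose a rational
basepoint $x$. In the case of good reduction we choose these points with
distinct reductions, away from $S$. Lemma \ref{semistable} now applies. Let $A$
be the monodromy algebra of $V$.

(1) Petrov \cite{Petrov} proves that a geometrically irreducible $\Qpb$-local
system on a smooth variety over a $p$-adic field is de Rham after twisting by a
character of the Galois group of that field. So each $\End(V^\sigma)$ is de
Rham, and hence so is $A[1/p]$.

Suppose that $A[1/p]$ has a Hodge--Tate weight $-j<0$. Projecting
$A\otimes\Cp$ to $\Cp(-j)$ and scaling gives a non-zero equivariant
$\Z_p$-linear map $f:A(j)\to\OO_{\Cp}$. By \eqref{decay}, for large $n$ it
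induces an equivariant map
$$(\Lambda/\II^n)(j)\to\OO_{\Cp}/p^{\lfloor rn\rfloor-c}.$$
The source is a lattice with weights in $[1,n+j]$. By Theorem \ref{key}, every
value of $f$ has valuation at least
$$\lfloor rn\rfloor-c-\beta(n+j)-\log_p(n+j)-c_K.$$
This tends to infinity with $n$, so $f=0$, a contradiction.

Thus the weights of $A[1/p]$ are non-negative. The trace form of this
semisimple algebra is non-degenerate and $G_K$-invariant, so the weights are
symmetric about zero. They therefore vanish. By Burnside's theorem $\End(V)_x$
is a quotient of $A\otimes\Qpb$, which proves (1) at $x$. Being de Rham with
given weights at one closed point implies the same at all of them, by Liu--Zhu
\cite{LZ}.

(2) By Sen's theorem \cite{Sen}, inertia acts through a finite group on a
Hodge--Tate representation with all weights zero. Enlarge $K'$ so that its
inertia group acts trivially on $\End(V)_x$, and let $F$ be the maximal
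unramified extension of $K'$. The image of the arithmetic fundamental group of
$X_F$ in $PGL(V)$ is then the geometric monodromy group $\Gamma$, by
Lemma \ref{torsion-free}.

For a closed point $y\in X_F$, the image of $G_{F(y)}$ in $\Gamma$ is finite by
(1) and Sen's theorem. It is trivial, since $\Gamma$ is torsion-free. So every
closed point of $X_F$ splits completely in the cover defined by any finite
quotient of $\Gamma$.

Let $\XX'$ be the minimal resolution of $\XX_{\OO_F}$. By Kerz--Schmidt
\cite[Proposition 4.1]{KS}, an \'etale cover of a dense open subset of a regular,
pure-dimensional, excellent scheme extends to an \'etale cover of the whole
scheme, provided it does so on the normalization of every curve meeting that
subset. In our case these curves are the closures of the closed points of $X_F$,
so the criterion applies. Thus $V$ factors through the fundamental group of
$\XX'$, which is $\pi_1^{\et}(\XX'_0)$. This equals $\pi_1^{\et}(\XX_0)$,
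because the resolution only replaces nodes by chains of rational curves.

(3) In genus at most one, $\dim H^1(\XX_0,\F_p)\leq1$. So $\Gamma$ is procyclic
by (2), and Lemma \ref{torsion-free} applies.
\end{proof}

\section{Galois action at places above $2$}\label{at-2}

In this section $X$ is an affine curve of genus $g$ with $s$ punctures, over a
number field $k$ of degree $d$. We assume that the punctures and the basepoint
are rational, and that $\overline X$ has semistable reduction everywhere. We
show that, for large $p$, triviality mod $p$ can be improved to triviality mod
$p^2$ on a cover with the same constant $\beta_K$.

\subsection{Small divisors}

Let $\Omega\subset\overline\Q^\times$ be a free Abelian group of finite rank
$b\geq1$, and let $|\cdot|$ be the sup norm in some basis. Given an embedding
$\overline\Q\to\Qpb$, put
$$\omega(n)=\max\{v(\xi-1):\ \xi\in\Omega,\ 0<|\xi|\leq n\}.$$

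\begin{lemma}\label{divisors}
The sum $\sum_{i\geq0}2^{-i}\omega(2^i)$ tends to zero as $p\to\infty$, uniformly
in the embedding.
\end{lemma}

\begin{proof}
All constants here depend only on $\Omega$. We may assume that $p$ is odd and
unramified in $\Q(\Omega)$, and that $\Omega$ consists of $p$-adic units. Then
$v(\xi-1)$ is a non-negative integer for $\xi\neq1$. When it is positive,
$v(\xi^m-1)=v(\xi-1)+v(m)$. Liouville's inequality and Yu's bound for $p$-adic
linear forms in logarithms \cite{Yu} give, respectively,
$$\omega(n)\leq\frac{c_1n}{\log p},\qquad\omega(n)\leq p^{c_1}(1+\log n).$$
Put $i_0=\lceil(c_1+1)\log_2p\rceil$. By the second bound, the terms with $i>i_0$
contribute $O(p^{-1}\log p)$.

Any $b+1$ elements $\xi_j$ of norm at most $2^{i_0}$ satisfy a non-trivial
relation $\prod\xi_j^{m_j}=1$ with $|m_j|\leq b!\,2^{bi_0}$. The non-zero $m_j$
thus have $v(m_j)\leq c_2$. Suppose that the numbers $v(\xi_j-1)$ were finite,
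positive, and more than $c_2$ apart from one another. Then the numbers
$v(\xi_j^{m_j}-1)$ with $m_j\neq0$ would be distinct, contradicting the
relation.

So $\omega(2^i)$ takes at most $b(c_2+1)$ positive values for $i\leq i_0$. If
such a value first occurs at $i$, its total contribution to the sum is at most
$2^{1-i}\omega(2^i)\leq2c_1/\log p$.
\end{proof}

\subsection{Frobenius on the monodromy algebra}

\begin{lemma}\label{frobenius}
There are integers $c\geq1$ and $p_1$, depending only on $(g,s,d)$, with the
following property. Let $p>p_1$, and let $A$ be the monodromy algebra of a finite
sum of irreducible arithmetic representations of level at least $1$. Then the
$c$-th power of any Frobenius element at a place above $2$ acts trivially
on $A$.
\end{lemma}

\begin{proof}
Let $q$ be the norm of the place. The eigenvalues of Frobenius on $H_1(X,\Z_p)$
are algebraic integers of bounded degree. For each of them, all conjugates have
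the same absolute value, which is $1$, $q^{1/2}$ or $q$. So they lie in a finite
set depending only on $g$ and $d$. Let $c$ be the order of the torsion subgroup
of the group generated by this set, and let $\Omega$ be the group of $c$-th
powers in it.

Let $\sigma$ be the $c$-th power of Frobenius. Each of its eigenvalues
$\lambda_j\in\Omega$ either equals $1$ or has complex absolute value at least
$\sqrt2$. By Betts--Litt \cite{BL}, $\sigma$ acts semisimply on every
$(\Lambda/\II^n)[1/p]$. For large $p$, distinct $\lambda_j$ have distinct
reductions. We may then write
$\varprojlim(\Lambda/\II^n)\otimes\OO_{\Cp}$ as the ring of non-commutative power
series in variables $y_j$ with $\sigma y_j\equiv\lambda_jy_j\bmod\II^2$.

For $r\geq0$ let $\mathcal R_r$ be the set of series $\sum a_wy^w$ over $\Cp$,
indexed by non-empty words $w$, with
$$v(a_w)\geq-r(|w|-1).$$
It is stable under $\sigma$. If $y'_j\in\mathcal R_r$ and
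$y'_j\equiv y_j\bmod\II^2$, then $\mathcal R_r$ has the same description in the
variables $y'_j$. This is the formal inverse function theorem, applied after
dividing all variables by $p^r$.

Suppose that such $y'_j$ satisfy $\sigma y'_j\equiv\lambda_jy'_j\bmod\II^{m+1}$.
Then $\sigma$ acts on $\II^{m+1}/\II^{2m+1}$ by multiplying the monomial
$(y')^w$ by the corresponding product $\lambda^w$. Write
$$\sigma y'_j\equiv\lambda_jy'_j+\sum_{m<|w|\leq2m}a_{j,w}(y')^w
\pmod{\II^{2m+1}}.$$
Semisimplicity forces $a_{j,w}=0$ whenever $\lambda^w=\lambda_j$. Omitting those
words, set
$$y''_j=y'_j-\sum_w\frac{a_{j,w}}{\lambda^w-\lambda_j}(y')^w.$$
Then $\sigma y''_j\equiv\lambda_jy''_j\bmod\II^{2m+1}$. We have
$|\lambda^w/\lambda_j|\leq c_3m$ in the norm of $\Omega$, with $c_3$ depending
only on $g$ and $d$. Since $|w|-1\geq m$, it follows that
$y''_j\in\mathcal R_{r'}$ with $r'=r+\omega(c_3m)/m$.

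Iterate this for $m=1,2,4,\dots$, starting from $r=0$. By Lemma \ref{divisors},
for large $p$ we obtain a rational $r<1$ and series $Y_j\in\mathcal R_r$ with
$Y_j\equiv y_j\bmod\II^2$ and $\sigma Y_j=\lambda_jY_j$.

By \eqref{decay}, the series in $\mathcal R_r$ converge in $A\otimes\Cp$. The
images of the $Y_j$ are $\sigma$-eigenvectors, or zero. They generate
$A\otimes\Cp$, since the $y_j$ are convergent series in them. A word containing
$m$ letters $Y_j$ with $\lambda_j\neq1$ has an eigenvalue of complex absolute
value at least $2^{m/2}$. As $\sigma$ has finitely many eigenvalues on
$A\otimes\Cp$, these letters generate a nilpotent ideal. That ideal is zero,
because $A\otimes\Cp$ is semisimple. So $A\otimes\Cp$ is generated by elements
fixed by $\sigma$.
\end{proof}

\subsection{Raising the level}

\begin{prop}\label{raise}
There is $p_0=p_0(g,s,d)$ with the following property. Let $p>p_0$, and let $V$
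be a finite sum of irreducible arithmetic representations of level at least $1$.
Let $\XX$ be a semistable model of $\overline X$ at any place of $k$ above $p$.
Then $V$ has level at least $2$ on a connected finite \'etale cover $X'\to X$
which is pulled back from $\XX_0$.
\end{prop}

\begin{proof}
Choose a lattice on which $V$ is trivial mod $p$. Let $\Pi'\subset\Pi$ be the
intersection of the $G_k$-conjugates of the kernel of $V$ mod $p^2$. The group
$B=\Pi/\Pi'$ is elementary Abelian, so it is a quotient of the $G_k$-module
$H_1(X,\F_p)$. We must show that it is a quotient of $H_1(\XX_0,\F_p)$.

Let $\psi=\det B:G_k\to\F_p^\times$. By semistability, $\psi$ is unramified at
the finite places away from $p$. The group $B$ is also a quotient of the image of
$\Pi$ in $A^\times$. By Lemma \ref{frobenius}, $\psi^c$ is therefore trivial at
the places above $2$.

Let $\mathfrak p\mid p$ have ramification index $e_{\mathfrak p}$ and residue
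degree $f_{\mathfrak p}$. We may assume $e_{\mathfrak p}<p-1$. As a module for
inertia at $\mathfrak p$, $H_1(X,\F_p)$ is an iterated extension of generic
fibers of finite flat group schemes. By Raynaud
\cite[\S3.3 and Th\'eor\`eme 4.1.1]{Ray}, each simple constituent $W$ has a unique
finite flat model. Moreover $\det W$ is the $n(W)$-th power of the fundamental
character of level one, where $0\leq n(W)\leq e_{\mathfrak p}\dim W$, and
$n(W)=0$ exactly when the model is \'etale, that is, when $W$ is trivial.

Let $n_{\mathfrak p}$ be the sum of the $n(W)$ over the constituents of $B$. Under
local class field theory the fundamental character sends the unit $2$ to
$2^{\pm f_{\mathfrak p}}$, the sign depending only on conventions. Global
reciprocity, applied to $\psi^c$ and the element $2\in k^\times$, gives
$$2^{c\nu}\equiv1\pmod p,\qquad
\nu=\sum_{\mathfrak p\mid p}f_{\mathfrak p}n_{\mathfrak p}\leq d(2g+s).$$
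For $p>2^{cd(2g+s)}$ this forces $\nu=0$. So all inertial constituents of $B$ are
trivial.

The multiplicity of the trivial constituent in $H_1(X,\F_p)$ is the toric rank of
the reduction of the Jacobian plus the $p$-rank of its Abelian part. This equals
$\dim H_1(\XX_0,\F_p)$. Hence the kernel of the surjection
$H_1(X,\F_p)\to H_1(\XX_0,\F_p)$ has no trivial constituent, and it maps to zero
in $B$.
\end{proof}

\section{Applications to monodromy}\label{applications}

\subsection{Explicit bounds}

\begin{proof}[Proof of Theorem \ref{explicit}]
We assume only that $\rho$ has level greater than $\beta_K$ (respectively
$\beta_K^{\mathrm{cr}}$). In genus at most one, Theorem \ref{local}(3) shows that
all constituents are trivial. So let $\rho$ be motivic. Take $U$ and
$H'\to H\to H''$ as in Definition \ref{motivic}, and let $\mathcal V$ be the middle
cohomology. Fix $y\in U$. Via $\C\simeq\overline K$, all the varieties and cycles
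below are defined over a finite extension $K'$ of $K$.

Let $\mathscr C$ be the category whose objects consist of a rational Hodge
structure $P$, a filtered $K'$-vector space $P_{\dR}$ and a de Rham representation
$P_p$ of $G_{K'}$, together with an isomorphism $P\otimes\Q_p\simeq P_p$ and
filtered isomorphisms
$$P\otimes\C\simeq P_{\dR}\otimes_{K'}\C,\qquad D_{\dR}(P_p)\simeq P_{\dR}.$$
This is a rigid Abelian tensor category. The Hodge numbers of an object agree
with its Hodge--Tate multiplicities. By the de Rham comparison theorem
\cite{Tsuji}, the cohomology of smooth projective $K'$-varieties takes values in
$\mathscr C$, compatibly with K\"unneth isomorphisms, Poincar\'e duality and
algebraic correspondences.

Let $\mathcal A$ be the image of $\Q[\pi_1(U,y)]$ in $\End(\mathcal V_y)$. We claim
that it is a subobject in $\mathscr C$. By the theorem of the fixed part
\cite[II, 4.1.1]{De}, the space $Z=\End(H_y)^{\pi_1(U,y)}$ is the image of the
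cohomology of smooth projective compactifications of fiber products of the
families defining $H$. So $Z$ is a subobject of $\End(H_y)$. The local system $H$
is semisimple \cite[II, 4.2.6]{De}. Hence the image of $\Q[\pi_1(U,y)]$ in
$\End(H_y)$ is the commutant of $Z$. It is thus the kernel of the commutator
morphism
$$\End(H_y)\to\Hom(Z,\End(H_y)),$$
and is a subobject. Its action on the subquotient $\mathcal V_y$ defines a morphism
to $\End(\mathcal V_y)$ with image $\mathcal A$. This proves the claim.

Now $\mathcal A\otimes\Qpb=\prod\End(V_i)_y$, where the $V_i$ are the distinct
constituents of $\mathcal V\otimes\Qpb$. This is equivariant for an open subgroup of
$G_{K'}$. Each $V_i$ is trivial or a constituent of $\rho$. By
Theorem \ref{local}(1), all Hodge--Tate weights of $\mathcal A$ vanish. So
$\mathcal A$ has Hodge type $(0,0)$.

The monodromy group of $\mathcal V$ therefore preserves the Hodge decomposition of
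$\mathcal V_y$. It also preserves a polarization and a lattice, so it is finite. By
Lemma \ref{torsion-free}, every constituent of $\rho$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
If $(g,s)=(1,0)$, replace $X$ by its Jacobian, which does not change the complex
curve. Embed the purely transcendental subfield $k_0\subset k$ in $\Q_p$. The
degrees of the factors of $k\otimes_{k_0}\Q_p$ add up to $d$, so some factor $K_0$
has $v([K_0:\Q_p])\leq v(d)$. The embedding $k\to K_0$ extends to an isomorphism
$\C\simeq\overline{K_0}$.

For $p$ odd, let $q$ be an odd prime which is a primitive root mod $p^2$. For $p=2$
let $q=3$. Let $K$ be obtained from $K_0$ by adjoining the punctures and the
$q$-torsion of the Jacobian. By the criteria of Raynaud and Deligne--Mumford, $X$
has semistable reduction over $K$ (in genus zero, over an unramified extension).
The ramification index of $K/K_0$ divides $s!\,|Sp_{2g}(\F_q)|$, and
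$$v\big(|Sp_{2g}(\F_q)|\big)=\sum_{i=1}^gv(q^{2i}-1)
=\sum_{j\geq0}\left\lfloor\frac{2g}{p^j(p-1)}\right\rfloor.$$
The factor $s!$ is not needed if the punctures are rational. We conclude by the
standard bound on the different, which gives
\begin{equation}\label{different}
\beta_K\leq1+v(e_K)+\frac2{p-1}.\qedhere
\end{equation}
\end{proof}

\subsection{Uniform boundedness}

\begin{proof}[Proof of Theorem \ref{uniform}]
Again replace $X$ by its Jacobian if $(g,s)=(1,0)$. Then $X$ has a non-constant
function over its field of definition $k$ of degree bounded in terms of $(g,s)$, and
so has infinitely many points of bounded degree. Let $J$ be the Jacobian of
$\overline X$. Adjoin to $k$ two such points, the punctures and $J[15]$. Remove one
of the two points and take the other as basepoint. We are now in the situation of
Section \ref{at-2}, and the degree of $k$ is still bounded. We rename it $d$.

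Take $p_0$ as in Proposition \ref{raise}, with $p_0\geq\max(d,3)$. Write $M=M_1M_2$,
where $M_1$ is the product of the exact prime power divisors $p^N$ of $M$ with
$p\leq p_0$ and $N\leq3+\log_2d$. Then $M_1$ is bounded in terms of $(g,s,d)$. Let
$\rho'$ be the graded lattice of a composition series of $\rho_\Q$. It is rationally
semisimple, non-trivial, and trivial mod $M$.

Let $p^N$ exactly divide $M_2$, with $N\geq1$. Choose any embedding
$\bar k\to\Qpb$, and extend it to $\C\simeq\Qpb$. Let $K$ be the corresponding
completion of $k$, and $\XX$ the semistable model. We claim that $\rho$ has level
greater than $\beta_K$ on a connected finite \'etale cover $X'\to X$ pulled back from
$\XX_0$. If $N>3+\log_2d$, take $X'=X$ and use \eqref{different}. Otherwise $p>p_0$,
so $\beta_K<2$, and we use Proposition \ref{raise}.

The cover $X'$ extends to a finite \'etale cover of $\XX$ over an unramified
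extension of $K$. So $X'$ has semistable reduction over a field with the same
constant $\beta_K$. The specialization maps of $X'$ and $X$ have the same kernel.
Applying Theorem \ref{local}(2) to $X'$, we find:
\begin{equation}\label{factors}
\rho'\otimes\Z_p\text{ factors through }\pi_1^{\et}(\XX_0)
\text{ at every place above }p.
\end{equation}

(1) If $\rho$ is motivic, Theorem \ref{explicit} applied to $X'$ shows that $\rho'$
has finite image. If $g\leq1$, then \eqref{factors} shows that its image is Abelian.
In both cases $\rho'$ is trivial by Lemma \ref{torsion-free}, a contradiction. So
$M_2=1$.

(2) Let $p^{N'}$ be the largest power of $p$ modulo which $\rho'$ is trivial. Then
$N'\geq N$, and some matrix entry of $(\rho'-1)/p^{N'}$ defines a surjective
homomorphism $\pi_1(X)\to\Z/p^N$. By \eqref{factors} it factors through
$\pi_1(\overline X)$, so it corresponds to an embedding $\mu_{p^N}\to J_{\bar k}$.

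At each place above $p$, the associated cover is \'etale over the semistable model.
The embedding therefore extends to a homomorphism
$\mu_{p^N}\to\operatorname{Pic}_{\XX}$ over the strictly henselian ring of integers.
As $\mu_{p^N}$ is connected over this ring, the image lies in
$\operatorname{Pic}^0_{\XX}$, the identity component of the N\'eron model. The kernel
is of multiplicative type and generically trivial, so the homomorphism is a closed
immersion.

Let $G\subset J_{\bar k}$ be the sum of these subgroups over all $p\mid M_2$. It has
order $M_2$; let $k'/k$ be a finite extension over which the embeddings are defined.
Let $\mathcal G$ be the kernel of the isogeny $J\to J/G$ on connected N\'eron models,
and $\omega_{\mathcal G}$ its cotangent module at the identity. Faltings' formula
\cite[Lemma 5]{Fa} reads
$$h(J/G)=h(J)+\tfrac12\log M_2-\frac{\log|\omega_{\mathcal G}|}{[k':\Q]}.$$
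At each place above $p$, the group $\mathcal G$ contains $\mu_{p^N}$, whose cotangent
module is $\OO/p^N$. Thus $|\omega_{\mathcal G}|\geq M_2^{[k':\Q]}$, and
$$h(J/G)\leq h(J)-\tfrac12\log M_2.$$
The stable Faltings height is bounded below in terms of the dimension (Bost; see the
appendix of \cite{GR}). Hence $M_2\leq c(g)e^{2h(J)}$.
\end{proof}

\begin{remark}\label{higher}
Let $X$ be a normal variety of any dimension over $k$. Embed a smooth dense affine
open subset in projective space, and let $(g,s)$ be the type of a general linear
curve section. Such a section surjects on $\pi_1(X)$. It can be chosen over $k$, and
so as to meet any given dense open set. So Theorem \ref{uniform}(1) and
Corollary \ref{degree} hold for $X$, with these values of $g$ and $s$.

The proof of Theorem \ref{uniform}(2) uses only that the constituents of $\rho$ are
arithmetic, and this survives specialization to a number field. It therefore
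recovers the main theorem of \cite{L16} in full, without an open image theorem.
\end{remark}

\subsection{Sharpness of the bounds}

We construct hypergeometric local systems whose monodromy at $1$ is $p$-adically
very close to the identity. Pulling back along $t\mapsto t^M$ then deals with the
monodromy at $0$ and $\infty$.

\begin{proof}[Proof of Theorem \ref{examples}]
\emph{The local system.} Let $M_0$ be the product of the primes dividing $M$. For
$\zeta\in\mu_{M_0}$ put
$$m(\zeta)=\prod_{p\mid M,\ p\nmid\operatorname{ord}(\zeta)}(1-p),
\qquad\text{and let}\qquad
R_1(x)=\prod_{\zeta\in\mu_{M_0}}(x-\zeta)^{m(\zeta)}\in\Q(x).$$
For each $p\mid M$, the function $m$ sums to zero on every coset of $\mu_p$. Let
$j\geq1$ be large, and write $R=R_1^{M^j}=Q/P$. Here $P,Q\in\Z[x]$ are coprime monic
polynomials of the same degree $n\geq2$.

Let $W=\{f/P:f\in\Q[x],\ \deg f<n\}$. For $h\in W$ let $c(h)$ be the value of $xh$ at
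$\infty$, which is the sum of the finite residues of $h\,dx$. Define
$$T_Ph=xh-c(h),\qquad T_Qh=xh-c(h)R.$$
In the basis $x^i/P$ these are the companion matrices of $P$ and $Q$. They lie in
$GL_n(\Z)$, and
\begin{equation}\label{rank-one}
(T_P-T_Q)h=c(h)(R-1).
\end{equation}
Let $\mathcal H$ be the local system on $\PP^1\setminus\{0,1,\infty\}$ with local
monodromies $T_P$, $T_P^{-1}T_Q$ and $T_Q^{-1}$. By Levelt's theorem it is the
hypergeometric local system attached to $P$ and $Q$, and it is absolutely irreducible
\cite[Proposition 3.3 and Theorem 3.5]{BH}.

Such a local system is a multiplicative convolution of $n$ hypergeometric local
systems of rank one \cite[Theorem 5.3.1]{Katz}. It is therefore an eigenspace for
$\mu_M^{2n}$ in the middle cohomology of the family
$$\{(u_i,w_i)\in\mathbb G_m^{2n}:\ u_i^M+w_i^M=1\text{ for all }i\}\to\mathbb G_m,
\qquad(u,w)\mapsto\prod u_i^M.$$
Since $\mathcal H$ is defined over $\Q$, the Galois-conjugate eigenspaces are
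isomorphic to it. So every stable lattice in $\mathcal H$ arises from geometry, and is
motivic by Example \ref{motivic-examples}.

Let $\rho$ be the pullback of $\mathcal H$ to $X_M$ along $t\mapsto t^M$. If it were
reducible over $\C$, then $\mathcal H_\C$ would be isomorphic to its twist by a
non-trivial character of the cyclic covering group. The divisor of $R$ would then be
invariant under a non-trivial rotation. This is impossible, since $m(\zeta)=m(1)$
only for $\zeta=1$. The image of $\rho$ is generated by $T_P^M$ and the conjugates of
$T_P^{-1}T_Q$ by powers of $T_P$.

\emph{The norm.} Let $p^a$ exactly divide $M$, with $a\geq1$, and fix a rational
number $0<\lambda<\frac1{p-1}$. For $\eta\in\mu_{M_0/p}$, let $\mathcal B_\eta$ be the
ring of Laurent series in $x-\eta$ over $\Cp$ which converge on the circle
$v(x-\eta)=\lambda$. It carries the valuation
$$v_\eta\Big(\sum_ib_i(x-\eta)^i\Big)=\min_i\big(v(b_i)+i\lambda\big).$$
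Let $\mathcal B_\eta^+$ be the subring of power series. Each root of $P$ lies strictly
inside exactly one of these circles, and strictly outside the others. By partial
fractions, the map
$$W\otimes\Cp\to\bigoplus_\eta\mathcal B_\eta/\mathcal B_\eta^+$$
is injective. Let $v$ be the valuation on $W\otimes\Cp$ induced by the quotient
valuations. We also write $v$ for the associated valuation on operators.

The operator $T_P$ is induced by multiplication by $x$, so it is an isometry.
Expanding $x^M-1$ about $\eta$ gives
$$v(T_P^M-1)\geq\min_{1\leq i\leq M}\big(a-v(i)+i\lambda\big).$$
Since $v(i)\leq\frac{i-1}{p-1}$, the right side tends to $a+\frac1{p-1}$ as
$\lambda\to\frac1{p-1}$.

Next, $c(h)$ is the sum over $\eta$ of the coefficients $b_{-1}$ of $h$. So
$v(c(h))\geq v(h)+\lambda$. Because $m$ sums to zero on the cosets of $\mu_p$,
$$R_1=\prod_{\eta'\in\mu_{M_0/p}}\ \prod_{\zeta\in\eta'\mu_p}
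\Big(1+\frac{\eta'-\zeta}{x-\eta'}\Big)^{m(\zeta)}.$$
Hence $v_\eta(R_1-1)\geq\frac1{p-1}-\lambda>0$ for every $\eta$. As $p\mid M$, it
follows that $v_\eta(R-1)\to\infty$ when $j\to\infty$. By \eqref{rank-one}, the same
is true of $v(T_P^{-1}T_Q-1)$.

\emph{The lattice.} Fix a rational $r$ with $a\leq r<a+\frac1{p-1}$. Choosing first
$\lambda$ and then $j$, we obtain
$$v(\rho(\gamma)-1)\geq r\qquad\text{for all }\gamma\in\pi_1(X_M).$$
Over a finite extension of $\Q_p$ containing an element of valuation $r$, the unit
ball is a lattice on which $\rho$ is trivial mod $p^r$. The unit ball
$L_p\subset W\otimes\Q_p$ is a lattice, stable under $T_P$ and $T_Q$, on which $\rho$
is trivial mod $p^a$. A single large $j$ works for all $p\mid M$. Take the
$\Z$-lattice in $W$ whose completion is $L_p$ for $p\mid M$, and is spanned by the
$x^i/P$ at the other primes. On this lattice $\rho$ is trivial mod $M$.
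\end{proof}

\begin{remark}
The question closing \cite[\S7.3]{L16} asks whether the convergent group ring of a
curve over a finite field is spanned by Frobenius eigenvectors for some radius
depending only on the coefficient prime and the gonality. The answer is no. Reduce
$X_{p^a}$ modulo a prime different from $p$. This does not change the geometric
pro-$p$ fundamental group, and the representation above remains arithmetic. By the
first theorem of \cite[\S7]{L16}, the ring of radius $p^{-r}$ is not spanned by
Frobenius eigenvectors for any $r<a$.
\end{remark}

In our examples the number of punctures grows with the level. This leaves one purely
geometric uniformity undecided.

\begin{question}
Can the constant in Theorem \ref{uniform}(1) be chosen to depend only on $g$ and $s$?
\end{question}

\end{document}
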